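\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\DeclareMathOperator{\tr}{tr}
\newcommand{\hk}{hyper-K\"ahler}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}

\title{The third Betti number and the symmetries\\ of hyper-K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the third Betti number of a compact \hk{} manifold is at most 24, whatever its dimension and its second Betti number. From dimension 18 on we obtain the optimal bound $b_3\le 8$, and from dimension 36 on the optimal bound $h^{3,1}\le h^{1,1}+1$. In dimension at least six the results hold for orbifolds as well. In dimension four we get an inequality whose equality cases are exactly the Betti numbers of the two known families. We use it to show that a fourfold with $b_2\le 4$ has at most 55 elements in any finite symplectic group.
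\end{abstract}

\section*{Introduction}

By a \emph{\hk{} manifold} (or \emph{orbifold}) of dimension $2n$ we mean a compact connected K\"ahler manifold (or orbifold) $X$ carrying a K\"ahler metric with holonomy $\mathrm{Sp}(n)$. It has a holomorphic symplectic form $\sigma$, unique up to scale. Automorphisms fixing $\sigma$ are called \emph{symplectic}. We always assume $n\ge2$.

The finite symplectic groups of K3 surfaces were found by Mukai \cite{Mu}, and Kondo \cite{Ko} determined the largest finite group acting on such a surface. For fourfolds of type K3$^{[2]}$ the corresponding results are due to H\"ohn and Mason \cite{HM}, to Wawak \cite{Wa}, and to Comparin, Demelle and Quezada Mora \cite{CDQ}. The largest group has order 174960 and acts on the variety of lines of the Fermat cubic.

To treat manifolds of unknown deformation type one has to control the odd cohomology, which enters every fixed point formula with a minus sign. Little is known about it. Guan \cite{Gu} proved $b_3\le68$ for fourfolds. Voisin \cite{Vo} gave an exponential lower bound for a nonzero $b_3$ in terms of $b_2$. Sixfolds with $b_2\ge19$ have $b_3=0$ by \cite{FWWZ}. The recent proof of the SYZ conjecture gives finitely many deformation types with $b_2\ge5$ in each dimension \cite{EM}, and it leads to $b_2\le23$ for $n\ge10$ \cite{FWZb}. These last methods need an isotropic class. To our knowledge no upper bound for $b_3$ valid for all \hk{} manifolds was known in any dimension above four.

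The goal of this paper is to give a bound that does not even depend on the dimension.

\begin{thmA}
Let $X$ be a \hk{} manifold of dimension $2n\ge4$, or a \hk{} orbifold of dimension $2n\ge6$. Then $b_3(X)\le24$. More precisely:
\begin{enumerate}[(i)]
\item if $n\ge9$, then $b_3(X)\le8$ and $h^{4,1}(X)=h^{2,1}(X)$;
\item if $n\ge18$, then $h^{3,1}(X)\le h^{1,1}(X)+1$;
\item if $3\le n\le8$, then $b_3(X)$ is bounded as in Table \ref{table};
\item if $n=2$, then $(b_3+12)(88+4b_2-b_3)\le2160$. Hence $b_3\le8$ unless $(b_2,b_3)=(3,12)$, and the Euler characteristic is at least $48$.
\end{enumerate}
\end{thmA}

The bound in (i) is attained by generalized Kummer manifolds, and the one in (ii) by Hilbert schemes of K3 surfaces, for every $n$. Equality holds in (iv) exactly for $(b_2,b_3)=(23,0)$ and $(7,8)$. We expect $b_3\le8$ in all dimensions, but we do not prove it for $3\le n\le8$, nor do we exclude the pair $(3,12)$.

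Fourfolds with $b_2=23$ are of type K3$^{[2]}$ by \cite{FWZa}. A note there reports that the classification of all fourfolds with $b_2\ge5$ has been announced. Part (iv) lets us deal with the symmetries of the remaining ones.

\begin{thmB}
Let $X$ be a smooth \hk{} fourfold with $b_2\le4$. A nontrivial finite group of symplectic automorphisms of $X$ is one of
\[
\Z_3,\quad \Z_5,\quad \Z_7,\quad \Z_{11},\quad \Z_7:\Z_3,\quad \Z_{11}:\Z_5,\quad \Z_5^2 .
\]
\end{thmB}

Both theorems are unconditional. If the announced classification is granted, the bound 174960 holds for every \hk{} fourfold (Corollary \ref{kondo}).

Our tools have the following origins. The Lie bracket given by the Atiyah class is due to Kapranov \cite{Ka}, see also \cite{RW}. Hodge theory with coefficients in tensor bundles is due to Verbitsky \cite{Ve}. The evaluation of integrals by contractions goes back to Hitchin and Sawon \cite{HS}. One step of Proposition \ref{main} extends the Hodge index argument of \cite{Gu,Sa,BS}, and Hodge--Riemann relations on $\mathbb{P}(\Omega_X)$ were used to bound $b_2$ in \cite{FWWZ}. What we add is that products of $(p,1)$-classes can be computed exactly, by rotating them into $(1,p)$-classes, and then compared with the curvature.

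Section \ref{prelim} sets up the tensor calculus. Section \ref{bounding} proves parts (i)--(iii) of Theorem A. Section \ref{fourfolds} treats fourfolds and their automorphisms. The elementary estimates are collected in Appendix \ref{app}; none of them needs a computer.

\section{Preliminaries}\label{prelim}

In Sections \ref{prelim} and \ref{bounding}, $X$ is a \hk{} orbifold of dimension $2n\ge4$ with a fixed metric. We identify its tangent bundle $T$ with $\Omega_X$ by $\sigma$. By Bochner's principle holomorphic tensors are parallel, so $H^*(X,\mathcal O)=\C[\bar\sigma]/(\bar\sigma^{n+1})$. We write $(n)_r=n(n-1)\cdots(n-r+1)$.

\subsection{Tensor calculus}

We write a class $u\in H^q(X,T^{\otimes k})$ as $u_{a_1\dots a_k}$ and contract repeated indices with $\sigma$. Both $T$ and $\Lambda^{0,1}$ are treated as \emph{odd}, and all permutations follow the Koszul sign rule. So $\sigma$ is a symmetric tensor $\delta_{ab}$ with $\delta_{aa}=-2n$, and \emph{symmetric} tensors are the elements of $\Lambda^kT$. Classes with $q+k$ even commute. They obey the ordinary rules of tensor calculus in dimension $N$, specialized to $N=-2n$.

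The full contraction of two classes is written $u\cdot v$, and $|u|^2=u\cdot u$. This is a bilinear expression and may be negative. We put
\[
P_p=H^1(X,\Lambda^p_0T),\qquad \dim P_p=h^{p,1}-h^{p-2,1}\quad(2\le p\le n),
\]
where the subscript 0 means traceless. In particular $P_2=H^{2,1}$ has dimension $b_3/2$.

The bundles $T$ and $\Lambda^{0,1}$ are both associated with the standard representation of $\mathrm{Sp}(n)$. Let $j$ be its quaternionic structure, normalized by $\sigma(v,jv)>0$. Let $s=\sum e_i\wedge je_i\in\Lambda^{0,2}$, where $e_i,je_i$ is a unitary frame; this is a multiple of $\bar\sigma$. For $r\le n$ we identify a class in $H^{2r}(X,\mathcal O)$ with its coefficient at $s^r$. Among classes of degree two we write $\delta$ for $s\delta$. Let $\tau$ be the antilinear map given by $j$ on every factor of $\Lambda^{0,q}\otimes T^{\otimes k}$. Its fixed vectors are called \emph{real}.

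We also allow \emph{auxiliary indices}. They run over a fixed odd vector space with a quaternionic structure $\tau$ and an alternating form $g$, such that $g(v,\tau v)$ is real, nonzero and of constant sign for $v\neq0$.

\begin{lemma}\label{HR}
The map $\tau$ acts on cohomology, compatibly with products, permutations and contractions. Let $u\ne0$ be a real class of degree $q\in\{1,2\}$, with values in a parallel subbundle of $T^{\otimes k}$ without parallel sections, and with $l$ auxiliary indices. If $l$ and $q+k$ are even, then $(-1)^{(q+k+l)/2}|u|^2>0$.
\end{lemma}

\begin{proof}
This is a form of the Hodge theory of \cite{Ve}. The bundle $\Lambda^{0,*}$ is the spinor bundle. By the Lichnerowicz formula, twice the Dolbeault Laplacian is $\nabla^*\nabla$ plus the action of the curvature. The curvature lies in $\mathfrak{sp}(n)\otimes\mathfrak{sp}(n)$, with one factor acting on $\Lambda^{0,*}$ and the other on $T^{\otimes k}$. Hence the Laplacian commutes with $\tau$, with $s\wedge$ and with the adjoint of $s\wedge$. A product of classes is represented by the harmonic projection of the product of harmonic forms, which gives the first claim.

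The harmonic form of $u$ is primitive for $s$, since the subbundle has no holomorphic sections. For a nonzero primitive $v\in\Lambda^{0,q}$, the form $v\wedge jv\wedge s^{n-q}$ is a positive multiple of $(-1)^{q(q-1)/2}s^n$. So the $q$ form indices are paired like the other odd indices. Pairing $m=q+k+l$ odd indices of $u$ with those of $\tau u=u$ gives the Hermitian norm times the Koszul sign $(-1)^{m(m-1)/2}=(-1)^{m/2}$. The sign of $g$ is irrelevant as $l$ is even. Now integrate.
\end{proof}

The Atiyah class of $X$ is an antisymmetric tensor $f_{abc}$ of degree one. Its harmonic form is the curvature. So it is nonzero, and after rescaling it is real. Put $C_{ab}=f_{acd}f_{bcd}$. By Lemma \ref{HR} we may normalize $\tr C=1$. As an element of $H^{2,2}$, the class $C$ is a multiple of $c_2(X)$.

Let $f_e$ be the matrix $(f_{abe})$. Atiyah classes commute with all morphisms in the derived category. Hence every class $u\in H^q(X,T^{\otimes k})$ is \emph{invariant} \cite{Ka,RW}:
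\begin{equation}\label{inv}
\bigl(f_e^{(1)}+\dots+f_e^{(k)}\bigr)u=0,
\end{equation}
where $f^{(i)}_e$ acts on the $i$-th index. For $u=f$ this is the Jacobi identity. For $k=1$ it gives $Cu=0$, since $f_ef_e=-C$.

Finally we recall two standard formulas, written for $N=-2n$. Put $\nu=(n+1)(2n+1)$. The Weyl (traceless) parts of two algebraic curvature tensors $F,Q$ satisfy
\begin{equation}\label{weyl}
W_F\cdot W_Q=F\cdot Q+\frac{2}{n+1}\,\mathrm{Ric}_F\cdot\mathrm{Ric}_Q+\frac{1}{\nu}\,\mathrm{scal}_F\,\mathrm{scal}_Q .
\end{equation}
For $n\ge3$, the traceless part $S_0$ of a symmetric tensor $S_{abcd}$ satisfies
\begin{equation}\label{sym}
|S_0|^2=|S|^2+\frac{3}{n-2}\,|S_{abcc}|^2+\frac{3\,(S_{aacc})^2}{4(n-1)(n-2)} .
\end{equation}

\subsection{Hyper-K\"ahler manifolds and their cohomology rings}

We regard a symmetric tensor as a polynomial in a vector variable $x$. Then the cup product on $H^*(X,\C)=\bigoplus H^q(X,\Lambda^pT)$ is the product of polynomials. Let $\langle y\rangle$ be the Gaussian average of $y$, that is, the sum of the contractions over all pairings of the factors $x$. For $y\in H^{2p,2r}$ put
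\[
I(y)=(n)_r\langle y\rangle ,
\]
and put $I=0$ in the other bidegrees. Contracting with $\sigma^{n-p}/(n-p)!$ produces exactly the sum over pairings. So $I(y)$ equals $\int_Xy\,e^{\sigma+\bar\sigma}$ up to a factor $\gamma_0\gamma_1^p\gamma_2^r$, with nonzero constants $\gamma_i$.

\begin{lemma}\label{J}
There is a ring automorphism $J$ of $H^*(X,\C)$ such that $JH^{p,q}=H^{q,p}$, $J^2=(-1)^{p+q}$, $I\circ J=I$ and $JC=C$. On $H^{2,1}$ it is given by $\kappa\mapsto\kappa\xi_0$, where $\xi_0\in H^1(X,T)$ is a nonzero multiple of the K\"ahler class.
\end{lemma}

\begin{proof}
The group $\mathrm{SU}(2)$ of unit quaternions acts on the algebra of forms and commutes with the Laplacian. So it acts on the cohomology ring, fixing the integral and $c_2$. A suitable Weyl element exchanges $\sigma$ and $\bar\sigma$. Conjugating it by a rescaling of the bigrading absorbs $\gamma_1,\gamma_2$ and gives $J$.

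Since $H^{3,0}=0$, the space $H^3$ is a sum of standard representations of $\mathrm{SU}(2)$. Hence $J$ is proportional on $H^{2,1}$ to the lowering operator. That operator is contraction with the K\"ahler form, viewed as a section of $\Lambda^{0,1}\otimes T$.
\end{proof}

In the next lemma, classes of odd degree are made even by an auxiliary index or by Grassmann coefficients.

\begin{lemma}\label{wick}
Let $y_i\in H^{p_i,1}$ for $i=1,\dots,2r$, where $r\le n$, $1\le p_i\le n$ and $\sum p_i=2m$. Then
\[
\langle y_1\cdots y_{2r}\rangle=\frac{(n)_m}{(n)_r}\sum\ \prod_{\{a,b\}}\frac{n\,\langle y_ay_b\rangle}{(n)_{(p_a+p_b)/2}},
\]
where the sum is over the pairings of $\{1,\dots,2r\}$ with all $p_a+p_b$ even.
\end{lemma}

\begin{proof}
The classes $Jy_i\in H^{1,p_i}$ are linear in $x$. So $I(\prod y_i)=I(\prod Jy_i)$ is $(n)_m$ times the sum over pairings of $\prod\langle Jy_a\,Jy_b\rangle$. This includes the case $m>n$, where both vanish. The case $r=1$ expresses $\langle Jy_a\,Jy_b\rangle$ through $\langle y_ay_b\rangle$.
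\end{proof}

\section{Bounding Hodge numbers}\label{bounding}

\subsection{The inequality}

Let $2\le p\le n$ and let $K\subset P_p$ be a $\tau$-stable subspace of dimension $d>0$. If $p$ is odd, let $\varphi^1,\dots,\varphi^d$ be an orthonormal basis of $K$, real up to a common phase, and put $D=d$. If $p$ is even, then $\tau$ is a quaternionic structure on $K$. The inclusion of $K$ is then a real class $\varphi^i$ with one auxiliary index. By the proof of Lemma \ref{HR}, the form $g^{ij}=\varphi^i\cdot\varphi^j$ is of the required kind. We use it to contract auxiliary indices, and put $D=g^{ii}=-d$.

In both cases we define real classes of degree two by
\[
\Gamma_{ab,cd}=D^{-1}\varphi^i_{ab\dots}\varphi^i_{cd\dots},\qquad B_{ac}=\Gamma_{ab,cb},
\]
where the dotted indices are contracted. Then $\tr B=1$. We attach to $K$ three real numbers
\[
Y=\tr B^2,\qquad u=\Gamma_{ab,cd}\Gamma_{ab,cd},\qquad u'=\Gamma_{ab,cd}\Gamma_{ac,bd}.
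\]
We write $Z^i=\varphi^i(x,\dots,x)$ and
\[
e=\frac{p-1}{2p(n-1)},\qquad \alpha=(n+3)(2n+1).
\]

\begin{lemma}\label{traces}
We have $\tr(CB)=-e$, and $\xi\cdot B\xi=-e|\xi|^2$ for all $\xi\in H^1(X,T)$.
\end{lemma}

\begin{proof}
Let $M$ be $C_{ab}$ or $\xi_a\xi_b$. Since $\varphi^i$ is traceless,
\[
\langle M(x,x)Z^iZ^i\rangle=\bigl(\tr M+2p\tr(MB)\bigr)\langle Z^iZ^i\rangle .
\]
The left side also equals $\frac{n-p}{n-1}\tr M\,\langle Z^iZ^i\rangle$. For $M=\xi\xi$ this is Lemma \ref{wick}. For $M=C$ apply $J$. The vectors $JZ^i$ are killed by $C$, so $I(CZ^iZ^i)=(n-p)\,I(Z^iZ^i)$, which is the same statement. Comparing the two expressions gives $\tr(MB)=-e\tr M$.
\end{proof}

By the Jacobi identity, $F_{abcd}=f_{abe}f_{cde}$ is an algebraic curvature tensor. It has $\mathrm{Ric}_F=C$ and $|F|^2=\tr C^2$. Formula \eqref{weyl} and Lemma \ref{HR} give $\nu|W_F|^2=\alpha\tr C^2+1\le0$. So we can write
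\begin{equation}\label{R}
\tr C^2=-1/R,\qquad 0<R\le\alpha,\qquad -\nu|W_F|^2=\alpha/R-1 .
\end{equation}

\begin{proposition}\label{main}
Suppose that $2(u'-u)\le-\lambda-\mu Y$ for real numbers $\lambda$ and $\mu\ge0$. Put
\begin{gather*}
b=\nu\mu+2(2n+1),\qquad a=b(2e-2ne^2)-\nu\lambda-1,\\
c=1+2e\nu\Bigl(\frac1{p-1}-\frac1{n+1}\Bigr),\qquad r=1-2ne .
\end{gather*}
Then $a(\alpha/R-1)\ge c^2$, and
\begin{equation}\label{ineq}
a\ \ge\ \frac{(2n+1)c^2+2cr\sqrt{\alpha b}+br^2}{(n+2)(2n+1)} .
\end{equation}
\end{proposition}

\begin{proof}
Note that $c>0$ and $r\ge0$. Put $B'=B+e\delta$ and $Y'=\tr B'^2=Y+2e-2ne^2$.

\emph{Four indices.} The tensor $Q_{abcd}=\Gamma_{ac,bd}-\Gamma_{ad,bc}$ is an algebraic curvature tensor with $\mathrm{Ric}_Q=-B$ and $|Q|^2=2(u-u')$. By \eqref{weyl} and the hypothesis,
\[
-\nu|W_Q|^2=2\nu(u'-u)-2(2n+1)Y-1\le a-bY' .
\]
Applying $f^{(1)}_e$ to \eqref{inv} gives $\sum_{k\ge2}f_e^{(1)}f_e^{(k)}\varphi^i=C^{(1)}\varphi^i$. We contract with $\varphi^i$ and use its symmetry:
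\[
F\cdot Q=2f_{abe}f_{cde}\Gamma_{ac,bd}=\frac{2\tr(CB)}{p-1}=-\frac{2e}{p-1}.
\]
So $\nu\,W_F\cdot W_Q=-c$ by \eqref{weyl}. The pairing on real traceless classes of degree two with four indices is negative definite. The Cauchy--Schwarz inequality gives
\begin{equation}\label{four}
(\alpha/R-1)(a-bY')\ge c^2 .
\end{equation}
In particular $R<\alpha$.

\emph{Two indices.} On real symmetric matrices of degree two, the form $\tr(MM')$ is negative on $\delta$ and positive definite on the traceless ones. As $\tr C^2<0$, it is positive definite on $C^\perp$. Choose a real $\xi\ne0$ in $H^1(X,T)$ and put
\[
\Pi_{ab}=\xi_a\xi_b/|\xi|^2,\qquad V=\delta-\Pi+RC .
\]
We have $\tr(\Pi C)=0$. Lemma \ref{traces} gives $\tr(B'C)=\tr(B'\Pi)=0$. Hence $V,B'\in C^\perp$, with $\tr V^2=R-2n-1$ and $\tr(VB')=r$. Therefore
\begin{equation}\label{two}
R\ge2n+1,\qquad Y'\ge0,\qquad (R-2n-1)\,Y'\ge r^2 .
\end{equation}

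The first claim follows from \eqref{four} and $Y'\ge0$. Moreover \eqref{four} says that $a+c^2\ge\frac{\alpha c^2}{\alpha-R}+bY'$. Multiply by $(\alpha-R)+(R-2n-1)=(n+2)(2n+1)$. By Cauchy--Schwarz and \eqref{two} we get
\[
(n+2)(2n+1)(a+c^2)\ge(c\sqrt\alpha+r\sqrt b)^2,
\]
which is \eqref{ineq}.
\end{proof}

It remains to find admissible values of $\lambda$ and $\mu$.

\begin{lemma}\label{values}
The hypothesis of Proposition \ref{main} holds in the following cases:
\begin{enumerate}[(i)]
\item $p=2$, with $\lambda=\frac{3n-5}{2(n-1)^2}\bigl(1-\frac2d\bigr)-\frac2d$ and $\mu=4$;
\item $p=3$ and $d=2$, with $\lambda=\frac{1-w}{9}$ and $\mu=3$, where $w=\frac{(n-3)(n-4)(n-5)}{(n-1)^2(n-2)}$;
\item $p=4$, with $\lambda=\frac1{(n-1)(n-2)}$ and $\mu=\frac4{n-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Here the $\varphi^i$ are matrices, $u=1/D$, $D^2Y=\tr(\varphi^i\varphi^i\varphi^j\varphi^j)$ and $D^2u'=\tr(\varphi^i\varphi^j\varphi^i\varphi^j)$. Counting pairings gives
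\[
\langle Z^iZ^iZ^jZ^j\rangle=4(D^2+2D)+16D^2(2Y+u').
\]
By Lemma \ref{wick} this equals $4(D^2+2D)\frac{(n-2)(n-3)}{(n-1)^2}$. Solving for $u'$ gives the claim, with equality.

(ii) For $\varphi=\cos\theta\,\varphi^1+\sin\theta\,\varphi^2$ put
\[
(B_\theta)_{ab}=\varphi_{acd}\varphi_{bcd},\qquad t_\theta=\varphi_{abe}\varphi_{cde}\varphi_{acg}\varphi_{bdg}.
\]
Counting pairings gives $\langle\varphi(x,x,x)^4\rangle=108(1+18\tr B_\theta^2+12t_\theta)$. By Lemma \ref{wick} this equals $108w$.

Now average over $\theta$. The mean of the quartic form $t_\theta$ is $\frac32u'$. The class $B_\theta-B$ is real and traceless with mean zero, so the mean of $\tr B_\theta^2$ is at least $Y$. Thus $u'\le\frac{w-1}{18}-Y$.

Next put $B^{ij}_{ab}=\varphi^i_{acd}\varphi^j_{bcd}$. Regrouping the four factors of $u$ gives
\[
4u=\sum_{i,j}|B^{ij}|^2=2Y+\tfrac12|B^{11}-B^{22}|^2+2|B^{12}|^2\ge2Y
\]
by Lemma \ref{HR}. The claim follows.

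(iii) Put $\Gamma^{ij}_{ab,cd}=\varphi^i_{abef}\varphi^j_{cdef}$. Regrouping the four factors gives $|\Gamma^{ij}|^2=D^2u$. The class $\Gamma^{ij}-g^{ij}\Gamma$ has no component along the unique invariant of $\Lambda_0^2T\otimes\Lambda^2_0T$. Lemma \ref{HR} with $(q,k,l)=(2,4,2)$ shows that its square $(D^2-D)u$ is nonnegative. Hence $u\ge0$.

The symmetrization $S$ of $\Gamma$ has $|S|^2=\frac13(u+2u')$ and $S_{abcc}=\frac23B_{ab}$. Since $|S_0|^2\le0$, formula \eqref{sym} gives $u+2u'\le-\lambda-\mu Y$. Finally $2(u'-u)\le u+2u'$.
\end{proof}

\subsection{Finding classes of type \((4,1)\)}

For $p=2$, inequality \eqref{ineq} only gives a bound on $b_3$ that grows with $n$. The uniform bound comes from the following construction.

\begin{proposition}\label{produce}
If $n\ge4$ and $b_3>8$, then $P_4\ne0$.
\end{proposition}

\begin{proof}
Let $\kappa=\sum\varepsilon_i\kappa_i$, where the $\kappa_i$ form a basis of $P_2$ and the $\varepsilon_i$ are Grassmann variables. This is an even symmetric matrix. Put
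\[
Z=\kappa(x,x),\qquad z=\frac{\tr\kappa^2}{4(n-1)},\qquad \xi=\xi_0,\qquad q=|\xi|^2\neq0 .
\]
The element $z$ is a nondegenerate two-form in the $\varepsilon_i$. Their number is even and greater than four, so $z^3\ne0$.

Up to order six in $\kappa$, Lemma \ref{wick} gives
\[
\langle e^{Z/2}\rangle=\sum_k\binom{n-k}{k}z^k,\qquad
\langle e^{Z/2}(\xi\cdot x)^2\rangle=q\sum_k\binom{n-1-k}{k}z^k .
\]
The quotient of these Gaussian averages is $\xi\cdot(1-\kappa)^{-1}\xi$. For $n\ge4$ the quotient of the two sums is $1-z+2z^2-5z^3$ modulo $z^4$. Thus
\begin{equation}\label{catalan}
\xi\cdot\kappa^2\xi=-qz,\qquad \xi\cdot\kappa^4\xi=2qz^2,\qquad \xi\cdot\kappa^6\xi=-5qz^3 .
\end{equation}

Let $\kappa'$ be a copy of $\kappa$ with independent variables. Put $Z'=\kappa'(x,x)$, $z'=\frac{\tr(\kappa\kappa')}{4(n-1)}$, $\eta=\kappa\xi$ and $\eta'=\kappa'\xi$. Polarizing \eqref{catalan} gives
\[
\eta'\cdot\eta=-qz',\qquad \eta'\cdot\kappa^2\eta+\eta\cdot\kappa'\kappa\eta=4qzz' .
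\]
By Lemma \ref{J} we have $\langle Z'Z(\eta\cdot x)^2\rangle=\langle(\eta'\cdot x)(\eta\cdot x)Z^2\rangle$, that is,
\[
2\tr(\kappa\kappa')\,\eta\cdot\eta+8\,\eta\cdot\kappa'\kappa\eta=2\tr(\kappa^2)\,\eta'\cdot\eta+8\,\eta'\cdot\kappa^2\eta .
\]
The first terms on the two sides agree. Hence $\eta'\cdot\kappa^3\xi=2qzz'$.

Now consider the vector $v=\kappa^3\xi+2zs\,\eta$ of degree four. We have found that
\[
v\cdot\eta'=0,\qquad |v|^2=(-5+8-4)qz^3\neq0 .
\]
Suppose $P_4=0$. Then $H^{4,1}=\sigma H^{2,1}$, and by conjugation $H^4(X,T)=sH^2(X,T)$. So $v=sv_0$, and $v_0\cdot\eta'=0$ because $s^3\ne0$. The coefficients of $\eta'$ span $H^2(X,T)$ by Lemma \ref{J}. Hence $|v_0|^2=0$ and $|v|^2=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem A (i)--(iii)]
We insert Lemma \ref{values} into \eqref{ineq}; the arithmetic is in Appendix \ref{app}.

For $p=4$ the inequality fails when $n\ge9$. So $P_4=0$, and $b_3\le8$ by Proposition \ref{produce}. For $p=3$ and $d=2$ it fails when $n\ge18$, so $\dim P_3\le1$. For $K=P_2$ it bounds the even number $d=b_3/2$ as in Table \ref{table}. There the left side is rounded up and the right side is rounded down.
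\end{proof}

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|}
\hline\hline
$n$ & left side of \eqref{ineq} & right side of \eqref{ineq} & $b_3\le$\\
\hline\hline
3 & $84/d+4.69$ & $14.53$ & 16\\ \hline
4 & $125/d+3.5$ & $18.22$ & 16\\ \hline
5 & $173.25/d+2.96$ & $21.55$ & 16\\ \hline
6 & $229.32/d+2.64$ & $24.73$ & 20\\ \hline
7 & $293.34/d+2.44$ & $27.86$ & 20\\ \hline
8 & $365.33/d+2.3$ & $30.95$ & 24\\ \hline
\end{tabular}
\caption{Bounds in dimensions 6 to 16}\label{table}
\end{table}

\section{Fourfolds and their automorphisms}\label{fourfolds}

In this section $X$ is a smooth \hk{} fourfold and $d=b_3/2$. By Riemann--Roch and Salamon's relation (see \cite{Gu}),
\begin{equation}\label{salamon}
3c_2^2-c_4=2160,\qquad c_4=48+12b_2-6d,\qquad b_3+b_4=46+10b_2 .
\end{equation}

\subsection{Betti numbers}

\begin{proof}[Proof of Theorem A (iv)]
The polynomial $w_k=\tr(x_ef_e)^k$ equals $-\gamma^kk!\,\mathrm{ch}_k(X)$ for a constant $\gamma\ne0$; the sign comes from the trace over an odd space. Counting pairings, with the Jacobi identity for the crossed one, gives $\langle w_2^2\rangle=1+2\tr C^2$ and $\langle w_4\rangle=\frac52\tr C^2$, as in \cite{HS}. Therefore
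\[
R=\frac{7c_2^2-4c_4}{c_2^2-2c_4}=\frac{496-2b_2+d}{64-2b_2+d}.
\]
For $n=p=2$ we have $\alpha=25$, $c=6$ and $a=9+45/d$. So Proposition \ref{main} gives $R\le5(d+5)/(d+1)$. For $d=0$ this is \eqref{R}. The denominator $64-2b_2+d$ is positive since $b_2\le23$ \cite{Gu}. Writing $b_3=4m$, the inequality becomes
\[
(m+3)(22+b_2-m)\le135,
\]
as claimed.

The two factors add up to $25+b_2\ge28$. Since $b_4\ge\binom{b_2+1}{2}$, \eqref{salamon} shows that the second factor is at least $(b_2^2-11b_2+84)/8>6$. If $m\ge4$, the product is therefore at least $7\cdot21>135$. If $m=3$, then $b_2=3$. The remaining assertions are immediate.
\end{proof}

From now on assume $b_2\le4$. Then $d\le6$ if $b_2=3$, $d\le4$ if $b_2=4$, and
\begin{equation}\label{range}
c_4\in\{48,60,72,84,96\}.
\end{equation}

\subsection{Fixed surfaces}

\begin{lemma}\label{surface}
A symplectic automorphism $g$ of $X$ of prime order $p$ has only isolated fixed points.
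\end{lemma}

\begin{proof}
Suppose that $g$ fixes a surface $\Sigma$. It is a torus or a K3 surface, with Euler number $\epsilon\in\{0,24\}$. Let $k\in\Z$ be the degree of $c_2$ of its normal bundle $\mathcal N$. For $y=\sigma+\bar\sigma$ put
\[
A=\int_Xy^4,\qquad A'=\int_Xc_2y^2,\qquad \beta=\int_\Sigma y^2>0 .
\]
The Hitchin--Sawon formula \cite{HS} gives $A'^2/A=384\int\mathrm{td}^{1/2}=(3024-c_4)/9$.

Resolve the transversal $A_{p-1}$ singularities of $X/\langle g\rangle$. We obtain a primitively symplectic orbifold $X'$ with isolated singularities. On $H^2(X')$ the Fujiki relations hold \cite{FM,BS}: for a quadratic form $q$, the number $\int v^4$ is a positive multiple of $q(v)^2$, and $\int c_2v^2$ is a multiple of $q(v)$.

An exceptional divisor $E$ over $\Sigma$ is a $\mathbb P^1$-bundle, with $y^3E=0$ and $y^2E^2=-2\beta$. Normalizing $q(y)>0$, we get $q(y,E)=0$ and $q(E)<0$. For two exceptional divisors, $E^2E'^2$ is a positive multiple of $q(E)q(E')+2q(E,E')^2>0$. So any two of them meet. Hence $p\le3$ and $\Sigma$ is the only fixed surface.

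For $p=2$ we have $E=\mathbb P(\mathcal N)$. For $p=3$ we have $\mathcal N=\ell\oplus\ell^{-1}$ and $E\cong\mathbb P(\mathcal O\oplus\ell^3)$. The normal bundle of $E$ is $K_E$. So on $X'$
\[
E^4=2p^2k,\quad c_2E^2=-2(\epsilon+p^2k),\quad y^4=\frac Ap,\quad c_2y^2=\frac{A'+(p^2-1)\beta}{p}.
\]
The last formula holds because resolving an $A_{p-1}$ point raises the orbifold Euler number by $p-1/p$.

The Fujiki relations say that $y^4\cdot E^4=9(y^2E^2)^2$ and $y^4\cdot c_2E^2=3\,y^2E^2\cdot c_2y^2$. For $p=2,3$ they become $pkA=18\beta^2$ and $3\beta A'/A=\epsilon+(2p-1)k$. Thus $k>0$ and
\[
3024-c_4=\frac{18\,(\epsilon+(2p-1)k)^2}{pk}.
\]
By \eqref{range} the left side lies in $[2928,2976]$. For $\epsilon=0$ the right side is $81k$ or $150k$, which misses this interval. For $\epsilon=24$ it is convex in $k$. If $p=2$, it equals $2916$ at $k=4,16$ and exceeds $2977$ at $k=3,17$. If $p=3$, it is at most $2916$ at $k=4,6$ and exceeds $2983$ at $k=3,7$. So there is no solution.
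\end{proof}

\subsection{Isolated fixed points}

We use the holomorphic Lefschetz formula, as was done for type K3$^{[2]}$ in \cite{Ca,HM}.

\begin{proof}[Proof of Theorem B]
Let $G$ be the group, and let $g\in G$ have order $m>1$ and $N$ fixed points. By Lemma \ref{surface}, the eigenvalues $\zeta_m^{\pm i},\zeta_m^{\pm j}$ at each fixed point are primitive $m$-th roots of unity. Put $a_i=1/(4\sin^2(\pi i/m))\ge\frac14$. Let $t$ and $v$ be the traces of $g$ on $H^{1,1}$ and $H^{1,2}$.

The representation $H^{1,2}$ is symplectic, hence isomorphic to its conjugate $H^{2,1}$. So $g$ has a rational characteristic polynomial on it. The Lefschetz formulas for $\mathcal O$ and $\Omega^1$ give
\begin{equation}\label{lef}
\sum a_ia_j=3,\qquad S:=\sum(a_i+a_j)=12+2t-v,
\end{equation}
with sums over the fixed points. All Galois conjugates of these equations hold too.

If $m=2$, then $N=48$, $S=24$ and $v=2t-12\le-8$, contradicting $d\le6$. So $|G|$ is odd. Since $G$ fixes a three-dimensional subspace of $H^2(X,\mathbb R)$, it acts trivially on $H^2$. Therefore $S=2b_2+8-v=c_4/6+d-v$.

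Some conjugate of the first sum has a term at least $a_1/4>m^2/(16\pi^2)$, so $m\le21$. For every even character $\chi$ modulo $m$ we have $\sum_{i}\chi(i)a_i=\frac{m^2}{2\pi^2}L(2,\chi)\neq0$. As $S$ is rational, all classes in $(\Z/m)^*/\pm1$ occur equally often among the $2N$ weights. Put $\psi=m\prod_{p\mid m}(1+1/p)$, and let $\phi$ be Euler's function. Then
\begin{equation}\label{equi}
\phi(m)\mid4N,\qquad S=N\psi/6,\qquad N(2\psi-3)<144 .
\end{equation}
The last inequality is $\sum(a_i-\frac14)(a_j-\frac14)>0$.

If $m=3$, then $N=27$, $S=18$ and $v=2b_2-10$. Since $v\ge-d/2$, we get $b_2=d=4$ and $c_4=72$, and $g$ fixes no vector of $H^{1,2}$. In particular $\Z_3^2\not\subset G$. An element of order $9$ would act on the four-dimensional space $H^{1,2}$ by primitive ninth roots of unity, which is impossible. An element of order $3p$ with $p=5,7$ would act by primitive cube roots. Then $S=18$ and $N(p+1)=27$, which is impossible too. So all nontrivial elements have prime order.

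Let $m=p\ge5$. Then $v=d-hp$ for an integer $h$ with $0\le h(p-1)\le d$, and $N(p+1)=c_4+6hp$. We combine this with \eqref{range} and \eqref{equi}.
\begin{itemize}
\item For $p=19$ there is no admissible $N$. For $p=13$ we get $N=3$ and $c_4=42$, which is excluded.
\item For $p=17$ we get $N=4$. At a fixed point, $i/j$ or $j/i$ lies in $\pm\{1,\dots,5\}$ modulo 17. So a conjugate of the first sum in \eqref{lef} is at least $a_1a_5+\frac3{16}>2.9+\frac3{16}>3$, a contradiction.
\item For $p=11$ we get $N=5$ and $c_4=60$.
\item For $p=7$ we get $N\in\{3,6,9\}$. Reducing modulo 4 gives $h=0$, so $c_4=8N\ne60$.
\item For $p=5$ we get $N<16$, and $5\mid N$ only if $c_4=60$.
\end{itemize}

Let $z\ne1$ be central in a Sylow $p$-subgroup $P$. The stabilizer in $P$ of a fixed point of $z$ acts freely on the nonzero tangent vectors. So it contains no $\Z_p^2$, and it equals $\langle z\rangle$. Hence $|P|/p$ divides the number of fixed points of $z$.

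It follows that $|G|$ divides $275$ if $c_4=60$, and divides $105$ otherwise. Groups of order $15$, $35$, $105$ or $275$ have elements of composite order. This leaves the groups in the statement.
\end{proof}

\subsection{The most symmetric fourfold}

We now drop the assumption on $b_2$. We know the classification below only from the note in \cite{FWZa}, so we state it as a hypothesis.

\begin{corollary}\label{kondo}
Assume that every \hk{} fourfold with $b_2\ge5$ is of type K3$^{[2]}$ or of generalized Kummer type.
\begin{enumerate}[(i)]
\item A finite group other than $\Z_5^2$ that acts faithfully and symplectically on some \hk{} fourfold does so on a fourfold of one of these two types.
\item A finite group $G$ acting faithfully on a \hk{} fourfold has order at most $174960$. Equality occurs only in type K3$^{[2]}$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Apart from $\Z_5^2$, the groups of Theorem B lie in $A_7$ or $L_2(11)$. These act symplectically in type K3$^{[2]}$ by \cite{HM}.

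(ii) Let $\widetilde G$ be the symplectic subgroup, and let $m$ be the order of the cyclic group $G/\widetilde G$. Let $L\subset H^2(X,\Z)$ be the coinvariant lattice of $\widetilde G$. As $G$ fixes a K\"ahler class, $\phi(m)\le b_2-1-\operatorname{rk}L$. For $b_2\le4$ this gives $|G|\le6\cdot55$. For type K3$^{[2]}$ the bound is in \cite{Wa,CDQ}.

In Kummer type, the kernel of the action on $H^2=U^{\oplus3}\oplus\langle-6\rangle$ has order 162 \cite{BNS}. Let $H$ be the image of $\widetilde G$ in $\mathrm O(L)$. It is enough to show that $m|H|<1080$. If $\operatorname{rk}L\le3$, then $m|H|\le18\cdot48$.

Otherwise $\operatorname{rk}L=4$ and $m\le6$, and we argue as in \cite{MTW}. The subgroup $H_0$ acting trivially on the discriminant group $\Z/6$ has index at most two in $H$. It has determinant one by \cite{Mo}, and it acts trivially on $L^\vee/L$. By \cite{Ni}, $L(-1)$ embeds primitively in $E_8$. Then $H_0$ extends by the identity on the complement, so it lies in the Weyl group of the roots of $L(-1)$. If these roots do not form $D_4$, that group has order at most 120, and $|H|\le120$. If they do, then $\det L$ is prime to 3, so $H=H_0$ has order at most 96.
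\end{proof}

\appendix
\section{Computations}\label{app}

We list the constants of Proposition \ref{main} in the three cases of Lemma \ref{values}.

\subsection{The case \(p=2\)}
Here
\begin{gather*}
a=\frac{(n+1)^2(2n+1)(2n-3)}{d\,(n-1)^2}+\frac{3(2n-1)(n+2)}{4(n-1)^2},\qquad b=(2n+1)(4n+6),\\
c=\frac{(2n-1)(n+2)}{2(n-1)},\qquad r=\frac{n-2}{2(n-1)} .
\end{gather*}
Substituting $n=3,\dots,8$ gives Table \ref{table}.

\subsection{The case \(p=3\)}
Here $b=(2n+1)(3n+5)$, $c=\frac23(n+2)$, $r=\frac{n-3}{3(n-1)}$, and
\[
a=\frac{(2n+1)(4n^3+12n^2-50n+2)}{9(n-1)^2(n-2)}-1<\frac{8n^3+35n^2+18n-19}{9(n-1)^2}.
\]
Drop the term $br^2$ in \eqref{ineq}. For $n\ge18$ we have $\sqrt{(n+3)(3n+5)}>1.73n+4$. So \eqref{ineq} would give
\[
8n^3+35n^2+18n-19>4(n+2)(n-1)^2+4(n-1)(n-3)(1.73n+4).
\]
This says that $2.92n^3-46.68n^2-73.24n+75<0$, which is false for $n\ge18$.

\subsection{The case \(p=4\)}
Here $b=\frac{6n(2n+1)}{n-2}$, $c=\frac{(2n-3)(n+2)}{4(n-1)}$, $r=\frac{n-4}{4(n-1)}$, and
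\[
a=\frac{42n^3-51n^2-120n+48}{16(n-1)^2(n-2)}<\frac{42n^2+33n-54}{16(n-1)^2}.
\]
Drop the term $br^2$ again. For $n\ge9$ we have $\sqrt{6n(n+3)/(n-2)}>9$. So \eqref{ineq} would give
\[
42n^2+33n-54>(2n-3)^2(n+2)+18(2n-3)(n-4).
\]
This says that $4n^3-10n^2-246n+288<0$. But the left side equals 180 at $n=9$ and increases from there.

\end{document}
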